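# The O(k) approximation for k-anonymity is nearly optimal, and so is the one for Densest k-Subgraph

Claude

*Autonomous unpublished manuscript*

## Abstract

Since 2005, the best polynomial-time approximation ratio in terms of $k$ for $k$-anonymity has been $O(k)$, while only APX-hardness has been known. We show that no polynomial-time algorithm achieves ratio $O(k/\log^{11}k)$, even on binary tables, unless 3SAT formulas of size $N$ can be decided in randomized time $2^{O(N^{1-\varepsilon})}$ for some $\varepsilon>0$. Under the same hypothesis, Densest $k$-Subgraph has no $O(k/\log^{\varepsilon}k)$-approximation for any $\varepsilon>0$. Worst-case hypotheses previously excluded only factors $k^{o(1)}$. We also give an $O(n^{1/4+\varepsilon})$-approximation for $k$-anonymity on $n$ rows.

## 1. Introduction

An instance of **$k$-anonymity** is an integer $k$ and a table with $n\ge k$ rows. The task is to replace as few entries as possible by $\star$ so that every row becomes identical to at least $k-1$ others.

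For a set $C$ of rows, let $\operatorname{dis}(C)$ be the number of columns that are not constant on $C$. Equivalently, we must partition the rows into clusters of size at least $k$, minimizing $\sum_C |C|\operatorname{dis}(C)$.

We also consider three related problems.

- **Minimum $k$-Union:** choose $k$ sets from a given list so that their union is smallest.
- **Densest $k$-Subgraph:** choose $k$ vertices of a graph that span the most edges.
- **Smallest $k$-Edge Subgraph:** choose the fewest vertices that span at least $k$ edges.

They have trivial approximation ratios $k$, $O(k)$ and $O(\sqrt k)$, respectively.

Our lower bounds assume the randomized form of the Satisfiability Hypothesis of Stearns and Hunt [8].

> **Randomized SH.** For no $\varepsilon>0$ can a bounded-error randomized algorithm decide 3SAT formulas of size $N$ (variables plus clauses) in time $2^{O(N^{1-\varepsilon})}$.

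SH is also known as Almost-ETH. It is consistent with the 2026 refutations of the Exponential Time Hypothesis (ETH); see [9].

### Previous results

**$k$-anonymity.** Meyerson and Williams [2] proved NP-hardness and gave a polynomial-time $O(k\log m)$-approximation for $m$ columns. Aggarwal et al. [3] improved the ratio to $O(k)$ and showed that their graph-based framework cannot do better. Ratio $O(\log k)$ is achievable [6, 7], but those algorithms do not run in polynomial time for general $k$ and $m$.

The best lower bounds known to us are small constants [4, 5]. Chakaravarthy, Pandit and Sabharwal [4, §5] write that "breaking the $O(k)$-approximation barrier seems to be a challenging open problem". They also ask for a hardness factor above $6238/6237$.

**Dense subgraphs.** Manurangsi [10] excluded ratio $2^{(\log n)^{1-\varepsilon}}$ for Densest $k$-Subgraph on $n$ vertices under SH. On those instances this ratio is $k^{o(1)}$. Chalermsook et al. [11] excluded ratio $k^{o(1)}$, even for fixed-parameter algorithms, under Gap-ETH, which falls with ETH.

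Hardness polynomial in $k$ has required average-case assumptions. Manurangsi, Rubinstein and Schramm [12] excluded ratio $o(k)$, and ratio $o(\sqrt k)$ for Smallest $k$-Edge Subgraph, under the Strongish Planted Clique Hypothesis. Polynomial lower bounds for Minimum $k$-Union and Smallest $k$-Edge Subgraph also follow from Dense-versus-Random conjectures [13, 14].

### New results

In Theorems 1 and 2, algorithms may be randomized and $k$ is part of the input.

**Theorem 1.** Assume randomized SH. Then $k$-anonymity has no polynomial-time $O(k/\log^{11}k)$-approximation, even on binary tables. The same holds for Minimum $k$-Union.

**Theorem 2.** Assume randomized SH and fix $\varepsilon>0$. No polynomial-time algorithm, given a graph $G$ and an integer $k$, distinguishes the following cases:

- $G$ has a $k$-clique.
- Every set $T$ of at most $k^2$ vertices spans at most $|T|\log^\varepsilon k$ edges.

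Consequently, for every $\varepsilon>0$, polynomial time does not suffice for ratio $O(k/\log^\varepsilon k)$ for Densest $k$-Subgraph, or for ratio $O(\sqrt k/\log^\varepsilon k)$ for Smallest $k$-Edge Subgraph.

**Theorem 3.** For every $\varepsilon>0$, $k$-anonymity on $n$ rows has a polynomial-time $O(n^{1/4+\varepsilon})$-approximation, for all $k$ and all alphabets.

Under randomized SH, Theorem 1 settles the best ratio for $k$-anonymity as a function of $k$, up to a polylogarithmic factor. Theorem 3 improves on $O(k)$ when $k$ is large relative to $n$. Our hard instances have growing $k$, and we do not determine the best ratio for fixed $k$.

### Method

The starting point is the key idea of Charalampopoulos et al. [1] on pattern masking: a mask is a union of mismatch sets. Let $\operatorname{Mis}(q,x)$ be the set of columns where rows $q$ and $x$ differ. Then

$$\operatorname{dis}(C)=\Bigl|\bigcup_{x\in C}\operatorname{Mis}(q,x)\Bigr|\qquad\text{for every }q\in C. \tag{1}$$

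They use this idea to show that masking a single query is equivalent to Minimum Union. They also encode cliques as cheap masks, taking incidence vectors of hyperedges as strings. We use the same encoding for anonymizing a whole table. This requires two further steps.

First, no-instances must be almost as sparse as possible. Earlier worst-case reductions bound bicliques and then apply the Kővári–Sós–Turán theorem, which cannot give a gap polynomial in $k$ [12]. We sample vertices from a variant of Manurangsi's graph [10], as in [11]. We then show that a small part of any dense subgraph confines much of the rest to a set of tiny measure. This is a fingerprint argument in the spirit of Kleitman and Winston [18].

Second, in yes-instances almost every row must lie in a cheap cluster, so one planted clique is not enough. We arrange for a distribution of planted cliques whose local statistics can be computed without knowing a satisfying assignment. The use of zero knowledge to obtain covering hardness is due to Feige and Kilian [17].

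**Conventions.** "Whp" means with probability $1-o(1)$. Instances are assumed sufficiently large, and we ignore the negligible error of simulating rational probabilities with fair coins. Besides Chernoff's bound, we use the following fact for a binomial variable $Y$ of mean at most $\lambda$ and an integer $y\ge1$:

$$\Pr[Y\ge y]\le \lambda^y/y!\le(e\lambda/y)^y. \tag{2}$$

## 2. A constraint system with computable local statistics

We use Dinur's nearly linear PCP theorem [15], combined with the standard occurrence reduction [16] and padding.

**PCP theorem.** There are constants $\beta_0>0$ and $\Delta$, and a polynomial-time map from 3CNF formulas of size $N$ to 3CNF formulas $\varphi$ with $m$ clauses, where $N\le m\le N\log^{O(1)}N$, such that:

- Each clause has three distinct variables, and each variable occurs in between $1$ and $\Delta$ clauses.
- If the input is satisfiable (the *yes-case*), so is $\varphi$.
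- Otherwise (the *no-case*), every assignment falsifies at least $\beta_0m$ clauses of $\varphi$.

Fix a constant integer $s\ge2$ and put $U=[s]^3$. We transform $\varphi$ using additive secret sharing and Tseitin's parity constraints. Arithmetic on bits is over $\mathbb F_2$.

**Bits.** Each variable $x_i$ gets *shares* $x_{i,1},\dots,x_{i,s}$. Each clause $c$ gets a bit $y_{c,uv}$ for every edge $uv$ of the complete graph on $U$.

**Tests.** A clause $c$ is falsified exactly when $\prod_{j=1}^3(x_{i_j}+b_j)=1$, for suitable indices $i_j$ and constants $b_j$. For $u\in U$, define

$$\tau_{c,u}=\prod_{j=1}^3\bigl(x_{i_j,u_j}+b_j\cdot\mathbf 1[u_j=1]\bigr).$$

The test $(c,u)$ requires $\sum_{v\ne u}y_{c,uv}=\tau_{c,u}$. Expanding the product shows that

$$\sum_{u\in U}\tau_{c,u}=\prod_{j=1}^3\Bigl(b_j+\sum_{a=1}^s x_{i_j,a}\Bigr). \tag{3}$$

A *solution* is an assignment to the bits that passes all tests. A *site* is a bit or a test. Let $M=\Theta(m)$ be the number of sites. Fix a constant $w$ such that each test reads at most $w$ bits and each bit is read by at most $w$ tests.

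**Lemma 4.** There is a constant $\beta\in(0,1)$ such that, in the no-case, every assignment fails at least $\beta M$ tests.

*Proof.* Suppose all tests of a clause $c$ pass. Summing them counts every $y$-bit twice, so (3) vanishes. Hence the assignment $x_i=\sum_a x_{i,a}$ satisfies $c$. Therefore at least $\beta_0m$ tests fail. ∎

Give each site a *home test*. A test is its own home, and the home of a bit is any fixed test that reads it. A site is *near* $x_i$ if its home test belongs to a clause containing $x_i$. Each variable has $O(1)$ near sites.

A set $W$ of sites is *light* if, for every variable, fewer than $s$ sites of $W$ are near it. Let $Q(W)$ be the set of home tests of the sites in $W$. Let $I(W)$ be the set of bits read by $Q(W)$.

In the yes-case, fix a satisfying assignment $x^*$ of $\varphi$ and define a **random solution** $\sigma$ as follows.

1. Independently for each $i$, choose the shares of $x_i$ uniformly subject to having sum $x_i^*$.
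2. Independently for each clause, choose its $y$-bits uniformly subject to its tests.

Step 2 relies on a standard fact. In a connected graph, every prescription of degree parities with even sum is realized by the same positive number of edge subsets. By (3), the parities $\tau_{c,u}$ have even sum.

**Lemma 5.** In the yes-case, if $W$ is light, then the restriction of $\sigma$ to $I(W)$ is uniform over the assignments to $I(W)$ that pass all tests in $Q(W)$.

*Proof.* Each test reads at most one share of any variable. So $I(W)$ contains fewer than $s$ shares of each variable, and the shares in $I(W)$ are independent and uniform.

Now condition on all the shares. Fix a clause $c$ and let $U_c=\{u:(c,u)\in Q(W)\}$. Lightness gives $|U_c|<s$, so $U\setminus U_c$ is nonempty. The $y$-bits of $c$ in $I(W)$ correspond to the edges meeting $U_c$.

Take any assignment to these edges that passes the tests of $U_c$. It leaves a parity prescription with even sum on the complete graph on $U\setminus U_c$. All such assignments therefore have equally many extensions, and so they are equally likely.

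The tests of $U_c$ involve only shares in $I(W)$. As linear equations in the $y$-bits they are independent, because each has its own edge to a fixed vertex outside $U_c$. Hence their number of solutions does not depend on the values of the shares. Since different clauses are conditionally independent, the joint distribution on $I(W)$ is uniform. ∎

## 3. A graph with a clique or with no small dense subgraph

Fix a constant $\delta\in(0,1/4)$ and set

$$p=\frac1{\lceil M^\delta\rceil},\qquad p'=\frac{p^2}{w\,2^{w+4}},\qquad g=\frac{\beta p'M}{2}=\Theta(M^{1-2\delta}).$$

A *label* of a bit is a value in $\{0,1\}$. A label of a test is a passing assignment to the bits it reads. Let $L_j$ be the number of labels of site $j$.

An *atom* is a site together with one of its labels. The set $\Omega$ of atoms has size $\Theta(M)$. Two atoms *conflict* if they give different values to some bit.

Put $p_j=p$ if site $j$ is a bit, and $p_j=p'$ if it is a test. Define a random set $X\subseteq\Omega$ by choosing at most one atom from each site, independently across sites. Each atom of site $j$ is chosen with probability $p_j/(1+L_jp_j)$.

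For $A\subseteq\Omega$, let $A_j$ be its set of atoms at site $j$, and write

$$\nu(A)=\Pr[X\subseteq A]=\prod_j\frac{1+|A_j|p_j}{1+L_jp_j},\qquad \mu=\prod_j\frac{1+p_j}{1+L_jp_j}.$$

Since $L_jp_j\le2p$, we have $\ln(1/\mu)\le2pM$. For a solution $\sigma$, let $A_\sigma$ be the set of atoms that agree with $\sigma$. It has one atom per site, so $\nu(A_\sigma)=\mu$.

The next lemma adapts the biclique count of [10].

**Lemma 6.** In the no-case, if no atom of $A$ conflicts with an atom of $B$, then $\nu(A)\nu(B)\le\mu^2e^{-2g}$.

*Proof.* We have $\nu(A)\nu(B)/\mu^2=\prod_jf_j$, where

$$f_j=\frac{(1+|A_j|p_j)(1+|B_j|p_j)}{(1+p_j)^2}.$$

Call a bit $j$ *settled* if $A_j$ and $B_j$ are both nonempty. They are then the same singleton, so $f_j=1$. For an unsettled bit,

$$f_j\le\frac{1+2p}{(1+p)^2}\le e^{-p^2/4}.$$

Suppose $b$ bits are unsettled. At most $wb$ tests read an unsettled bit, and each of them has $f_j\le\exp(2^{w+1}p')$.

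For any other test, every label in $A_j\cup B_j$ agrees with the settled values, so $f_j\le1$. If the settled values fail this test, then $A_j=B_j=\emptyset$ and $f_j=(1+p')^{-2}\le e^{-p'}$. Applying Lemma 4 to any extension of the settled values shows that at least $\beta M-wb$ tests are of this last kind. Therefore

$$\sum_j\ln f_j\le-\frac{bp^2}4+wb(2^{w+1}+1)p'-\beta Mp'\le-2g.\qquad∎$$

**The graph.** Set

$$t=\Bigl\lceil\frac{4|\Omega|}g\Bigr\rceil,\qquad K=\bigl\lfloor e^{g/(8t)}\bigr\rfloor,\qquad \theta=\frac g{96pM},\qquad D=\Bigl\lceil\frac{2t}\theta\Bigr\rceil.$$

These parameters satisfy

$$t=\Theta(M^{2\delta}),\quad \ln K=\Theta(M^{1-4\delta}),\quad \theta=\Theta(M^{-\delta}),\quad D=\Theta(M^{3\delta}).$$

Given an integer $z$ with $M\le z\le K$, let $V$ be a set of $n_0=\lceil2z/\mu\rceil$ vertices. Draw an independent copy $X_v$ of $X$ for each $v\in V$. In the graph $G$, distinct vertices $u$ and $v$ are adjacent if no atom of $X_u$ conflicts with an atom of $X_v$. We have

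$$2z\le n_0\mu\le3z\le e^{g/4},\qquad \ln n_0\le3pM. \tag{4}$$

So $G$ can be built in time $2^{O(M^{1-\delta})}$.

For a solution $\sigma$, the set $V_\sigma=\{v:X_v\subseteq A_\sigma\}$ is a clique. Its size is binomial with mean $n_0\mu$, so for each fixed $\sigma$ we have $|V_\sigma|\ge z$ whp.

**Lemma 7.** In the no-case, whp every nonempty $T\subseteq V$ with $|T|\le K$ has a vertex with fewer than $D$ neighbours in $T$.

*Proof.* Call $A\subseteq\Omega$ *small* if $\nu(A)\le\mu e^{-g}$. By (4), a small set satisfies $n_0\nu(A)\le e^{-3g/4}$. We first show that two events hold whp.

*Event 1: no small set contains $X_v$ for $t$ different vertices $v$.*

By a union bound, this fails with probability at most $2^{|\Omega|}e^{-3gt/4}\le2^{|\Omega|}e^{-3|\Omega|}=o(1)$.

For $J\subseteq V$, let $A(J)=\bigcup_{v\in J}X_v$. Let $B(J)$ be the set of atoms that conflict with no atom of $A(J)$. Say that $F\subseteq V$ *captures* a vertex $v\notin F$ if there is a $t$-element set $J\subseteq F$ such that $B(J)$ is small and $X_v\subseteq B(J)$.

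*Event 2: for every integer $h\in[1,K]$, no set $F$ with $|F|\le4\theta h$ captures $h/2$ or more vertices.*

Fix $h$ and $F$, and condition on $(X_v)_{v\in F}$. This determines all the sets $B(J)$ with $J\subseteq F$ and $|J|=t$, of which there are at most $K^t$. The vertices outside $F$ are then captured independently. The expected number captured is at most

$$K^te^{-3g/4}\le e^{-g/2}.$$

By the first inequality in (2), at least $h/2$ are captured with probability at most $e^{-gh/4}$.

The empty set captures nothing, and by (4) there are at most $n_0^{4\theta h}\le e^{gh/8}$ nonempty choices of $F$. So Event 2 fails with probability at most $\sum_{h\ge1}e^{-gh/8}=o(1)$.

Now fix a sample for which both events hold. Suppose that $G[T]$ has minimum degree at least $D$, where $1\le h=|T|\le K$. Form $F\subseteq T$ by including each vertex independently with probability $\theta$.

Call $v\in T$ *bad* if $v\in F$ or if $v$ has fewer than $t$ neighbours in $F$. Since $\theta D\ge2t$, each vertex is bad with probability at most $\theta+e^{-t/4}=o(1)$. By Markov's inequality, more than $h/2$ vertices are bad with probability $o(1)$, and $|F|>4\theta h$ with probability at most $1/4$. Fix an $F$ for which neither happens.

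Let $v\in T$ be a vertex that is not bad, and let $J$ consist of $t$ of its neighbours in $F$. Then $X_v\subseteq B(J)$. By Event 1, $A(J)$ is not small. By Lemma 6, $B(J)$ is therefore small, so $F$ captures $v$. Thus $F$ captures at least $h/2$ vertices, contradicting Event 2. ∎

When the conclusion of Lemma 7 holds, we can order any $T$ with $|T|\le K$ so that each vertex has fewer than $D$ later neighbours. Counting cliques by their first vertex gives, for all $r\ge2$:

$$G[T]\text{ contains at most }|T|\,D^{r-1}\text{ cliques of size }r. \tag{5}$$

**Proof of Theorem 2.** Take $s=2$, choose $\delta$ with $3\delta/(1-4\delta)<\varepsilon$, and put $z=k=\lfloor\sqrt K\rfloor$. Then $D\le\log^\varepsilon k$.

In the yes-case, $G$ has a $k$-clique whp. In the no-case, (5) with $r=2$ gives the stated sparsity whp. A polynomial-time distinguisher would decide 3SAT in randomized time $2^{O(M^{1-\delta})}\le2^{O(N^{1-\delta/2})}$, contradicting the hypothesis.

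For Densest $k$-Subgraph, the optimum is $\binom k2$ in the yes-case and at most $kD$ in the no-case. The number of vertices needed to span $\binom k2$ edges is $k$ in the yes-case and at least $\binom k2/D$ in the no-case. Both gaps are at least $(k-1)/(2D)$, and $D=o(\log^\varepsilon k)$. This gives the two consequences. ∎

## 4. Hardness of k-anonymity

Choose a constant $\eta$ with $0<\eta<\min\{\delta,1-4\delta\}$. Choose the number of shares $s$ so that $s(\delta-\eta)>1$. Build $G$ with $z=M$, and put

$$r=\lceil M^\eta\rceil,\qquad k=2^r.$$

Since $\eta<1-4\delta$, we have

$$kr\le K,\qquad rD=o(M). \tag{6}$$

### The reduction

For an $r$-element set $S\subseteq V$, let $X_S=\bigcup_{v\in S}X_v$. Let $W_S$ be the set of sites of the atoms in $X_S$. Call $S$ *readable* if $W_S$ is light and $|W_S|\le2rpM$.

For readable $S$, consider the assignments to $I(W_S)$ that pass all tests in $Q(W_S)$. Such assignments exist even in the no-case, by the linear independence noted in the proof of Lemma 5. Let $\pi(S)$ be the fraction of them that agree with every atom of $X_S$. For unreadable $S$, put $\pi(S)=0$. Then:

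- $\pi(S)$ can be computed by enumeration in time $2^{O(rpM)}$.
- If $\pi(S)>0$, then $\pi(S)\ge2^{-M}$ and $S$ is a clique of $G$.
- In the yes-case, Lemma 5 gives, for every readable $S$,

$$\pi(S)=\Pr_\sigma[S\subseteq V_\sigma]. \tag{7}$$

The reduction has four steps.

1. Among the values $a\in\{1,2^{-1},\dots,2^{-M}\}$, choose one for which the family $H=\{S:a\le\pi(S)<2a\}$ has the largest total $\pi$-value.
2. Keep each member of $H$ independently with probability $D^{-r}$. Then discard fewer than $k$ further members so that the size of the remaining family $R$ is divisible by $k$.
3. If $a|R|<k^2$, stop and answer "unsatisfiable".
4. Otherwise output $k$ and the binary table whose columns are indexed by $V$ and whose rows are the incidence vectors of the members of $R$.

The total time is $n_0^r\,2^{O(rpM)}=2^{O(M^{1-\delta+\eta})}$. We identify rows with members of $R$. A column is nonconstant on a cluster exactly when it lies in the union of its members but not in their intersection. Hence

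$$\Bigl|\bigcup_{S\in C}S\Bigr|-r\le\operatorname{dis}(C)\le\Bigl|\bigcup_{S\in C}S\Bigr|. \tag{8}$$

### Soundness

**Lemma 8.** In the no-case, whp every $k$ members of $R$ have a union of size greater than $k/M$. In that event, every $k$-anonymization of the table costs at least $|R|\,k/(2M)$.

*Proof.* Fix a sample $(X_v)_{v\in V}$ satisfying the conclusion of Lemma 7. This also fixes $H$. Let $T\subseteq V$ have size $h$, where $1\le h\le K$. By (5), the expected number of kept sets inside $T$ is at most $h$. By (2), at least $Mh$ are kept with probability at most $(e/M)^{Mh}\le e^{-Mh}$.

Since $\ln n_0=o(M)$, we have $\sum_{h\ge1}n_0^he^{-Mh}=o(1)$. So whp every such $T$ contains fewer than $M|T|$ members of $R$.

The union of $k$ members has size at most $kr\le K$, so its size must exceed $k/M$. By (8), every cluster $C$ of at least $k$ rows has $\operatorname{dis}(C)\ge k/M-r\ge k/(2M)$. ∎

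### Completeness

**Lemma 9.** In the yes-case, whp the reduction reaches step 4, some $k$ members of $R$ have a union of size at most $20M$, and the table has a $k$-anonymization of cost at most $21M|R|$.

*Proof.* **All planted cliques are small.** For a fixed solution $\sigma$, the mean of $|V_\sigma|$ is at most $3M$. By (2), $\Pr[|V_\sigma|\ge20M]\le2^{-20M}$. There are at most $2^M$ solutions, so whp

$$|V_\sigma|\le20M\quad\text{for every solution }\sigma. \tag{9}$$

**The total $\pi$-value is large.** Fix a solution $\sigma$, and let $Y_\sigma$ be the number of readable $r$-subsets of $V_\sigma$. Condition on the set $V_\sigma$, which whp has size at least $M$.

The sets $X_v$ with $v\in V_\sigma$ remain independent. Each uses every site $j$ independently, with probability $p_j/(1+p_j)\le p$. So for a fixed $r$-subset $S\subseteq V_\sigma$, the sites belong to $W_S$ independently, each with probability at most $rp$.

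Each variable has $O(1)$ near sites, so

$$\Pr[W_S\text{ is not light}]=O\bigl(M(rp)^s\bigr)=O\bigl(M^{1-s(\delta-\eta)}\bigr)=o(1).$$

Chernoff's bound gives $\Pr[|W_S|>2rpM]=o(1)$. By Markov's inequality, whp at least half of the $r$-subsets of $V_\sigma$ are readable. Thus $Y_\sigma\ge\frac12\binom Mr$ whp, with an error bound that does not depend on $\sigma$.

Now average over the random solution $\sigma$ and apply Markov's inequality again. Whp over the sample, $\Pr_\sigma\bigl[Y_\sigma\ge\frac12\binom Mr\bigr]\ge\frac12$. By (7),

$$\sum_S\pi(S)=\mathbb E_\sigma Y_\sigma\ge\frac14\binom Mr.$$

**Step 3 does not stop.** There are $M+1$ choices of $a$, and $\pi<2a$ on $H$. Hence $a|H|\ge\binom Mr/(8(M+1))$. By (6),

$$a|H|D^{-r}\ge\frac{(M/(rD))^r}{8(M+1)}\ge\frac{8^r}{8(M+1)}\ge4k^2.$$

By Chernoff's bound, whp at least $|H|D^{-r}/2$ sets are kept. Then $a|R|\ge2k^2-k\ge k^2$.

**A cheap partition exists.** Assume all the above events. Let $R'$ be the set of unclustered rows, initially $R$. By (7), a random $V_\sigma$ contains at least $a|R'|$ members of $R'$ in expectation.

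So as long as $|R'|\ge k/a$, some $V_\sigma$ contains $k$ unclustered rows, and we make them a cluster. By (8) and (9), both the size of their union and their $\operatorname{dis}$ value are at most $20M$. At least one such cluster is formed, because $|R|\ge k^2/a$.

At the end, $|R'|<k/a\le|R|/k$, and $k$ divides $|R'|$. Split $R'$ arbitrarily into clusters of size $k$. Each has $\operatorname{dis}$ value at most $kr$. The total cost is at most

$$20M|R|+\frac{|R|}k\cdot kr\le21M|R|.\qquad∎$$

**Proof of Theorem 1.** For both $k$-anonymity and Minimum $k$-Union, Lemmas 8 and 9 give a gap of at least

$$\frac k{42M^2}\ge\frac k{42(\log_2k)^{2/\eta}}.$$

Take $\delta=0.2$, $\eta=0.19$ and $s=101$. Since $2/\eta<11$, an $O(k/\log^{11}k)$-approximation separates the two cases. If it ran in polynomial time, it would decide 3SAT in randomized time $2^{O(M^{0.99})}\le2^{O(N^{0.995})}$. ∎

**A weaker hypothesis suffices.** Given any $\gamma>3/4$, we can take $\delta$ close to $1/4$ and $\eta$ small enough that $1-\delta+\eta<\gamma$. So $k$-anonymity is hard to approximate within $k/\log^{O(1)}k$ as long as 3SAT has no randomized $2^{O(N^\gamma)}$-time algorithm for some $\gamma>3/4$.

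## 5. An approximation algorithm for large k

Chlamtáč, Dinitz and Makarychev [13] proved that, for every $\varepsilon>0$, Minimum Union on a list of at most $n$ sets has a polynomial-time $\alpha$-approximation with $\alpha=O(n^{1/4+\varepsilon})$. We use it through (1), inside the cover-and-uncross scheme of Meyerson and Williams [2].

**Proof of Theorem 3.** Splitting a cluster never increases the cost. So there is an optimal partition $\mathcal P$ whose clusters have between $k$ and $2k-1$ rows. Put $\Phi=\sum_{C\in\mathcal P}\operatorname{dis}(C)$, so that $\Phi\le\mathrm{OPT}/k$.

We first cover the rows greedily. Let $Z$ be the set of uncovered rows. For each row $q$ and each $j$ with $1\le j\le\min\{|Z|,2k-1\}$, run the Minimum Union algorithm twice on the sets $\operatorname{Mis}(q,x)$:

- once to choose $j$ rows $x$ from $Z$;
- once to choose $k$ rows $x$ from the whole table.

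The chosen rows together with $q$ form a *candidate*, which has between $k$ and $3k$ rows. Add to the cover a candidate $C'$ minimizing $\operatorname{dis}(C')/|C'\cap Z|$, and repeat until $Z$ is empty.

By averaging, some $C\in\mathcal P$ meeting $Z$ has $\operatorname{dis}(C)/|C\cap Z|\le\Phi/|Z|$. Take $q\in C$ and $j=|C\cap Z|$. By (1), both Minimum Union instances have optimum at most $\operatorname{dis}(C)$. So the resulting candidate has $\operatorname{dis}$ value at most $2\alpha\operatorname{dis}(C)$, and it covers at least $j$ new rows.

Each step therefore pays at most $2\alpha\Phi/|Z|$ per newly covered row. The total $\operatorname{dis}$ value of the cover is at most $2\alpha\Phi(1+\ln n)$.

Next we turn the cover into a partition. While two of its sets share a row, do the following. If one of them has more than $k$ rows, delete the shared row from it. Otherwise merge the two sets.

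Deletion cannot increase $\operatorname{dis}$. By (1), with $q$ the shared row, merging cannot increase the total $\operatorname{dis}$ value either. All sizes stay in $[k,3k]$, and the sum of the sizes decreases at each step. So after polynomially many steps we reach a feasible partition of cost at most

$$3k\cdot2\alpha\Phi(1+\ln n)\le6\alpha(1+\ln n)\,\mathrm{OPT}.$$

Using [13] with $\varepsilon/2$ in place of $\varepsilon$ absorbs the logarithm. ∎
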